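\documentclass[10pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\e}{\varepsilon}
\newcommand{\Zj}{\mathcal{Z}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\vt}{\mathbin{\overline{\otimes}}}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\diag}{diag}

\begin{document}
\title{The Rohlin property for actions of non-amenable groups on the Jiang-Su algebra}
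\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We extend the weak Rohlin property from automorphisms to actions of countable groups. For a torsion-free group with the Haagerup property, we show that any two actions with the weak Rohlin property and property (SI) on the Jiang-Su algebra are cocycle conjugate. The same holds on every finite strongly self-absorbing $C^*$-algebra.

Such actions exist for all free-by-amenable groups, in particular for free groups and surface groups. For free groups they are generic. Property (SI), which is automatic for amenable groups, cannot be omitted.
\end{abstract}

\section{Introduction}
Connes proved that the hyperfinite II$_1$ factor $R$ has only one aperiodic automorphism up to outer conjugacy \cite{Con}. Ocneanu extended this to outer actions of amenable groups \cite{Ocn}, and Kishimoto obtained the counterpart for automorphisms of UHF algebras \cite{Kis}. The Jiang-Su algebra $\Zj$ \cite{JS} has no non-trivial projections, so Sato replaced Rohlin projections by positive elements which fill up the unit in trace. He proved that an automorphism of $\Zj$ with this weak Rohlin property is unique up to outer conjugacy \cite[Theorem 1.3]{Sat}. His passage from the trace to the norm rests on a comparison property of central sequences, called property (SI).

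Uniqueness of strongly outer actions on $\Zj$ was then proved for $\Z^2$ and the Klein bottle group by Matui and Sato \cite{MS1}, \cite{MS2}, and for a class of elementary amenable groups by Szab\'o \cite{Sz2}. Recently Gardella obtained it for all torsion-free amenable groups \cite[Corollary C]{Gar}. He deduced this from a classification of amenable actions, the stably finite counterpart of the theorem of Gabe and Szab\'o \cite{GS2}. These results do not cover any action of a non-amenable group on $\Zj$, since such an action preserves the trace and is never amenable. Moreover, Gardella and Lupini showed that strong outerness does not imply uniqueness for any non-amenable group \cite[Theorem B]{GL}.

In this paper we prove a uniqueness theorem which includes non-amenable groups. Throughout, $G$ is a countable group and $D$ is a finite strongly self-absorbing $C^*$-algebra, for example $\Zj$ or a UHF algebra of infinite type. We denote its unique trace by $\tau$ and identify $\pi_\tau(D)''$ with $R$. For a free ultrafilter $\omega$, let $D^\omega$ be the norm ultrapower and $R^\omega$ the tracial ultrapower, and set $D_\omega=D^\omega\cap D'$ and $R_\omega=R^\omega\cap R'$.

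\begin{definition}\label{DefR}
An action of $G$ on $R$ has the \emph{Rohlin property} if the following hold.
\begin{itemize}
\item[(R1)] There is a $G$-invariant unitary $V\in(R\vt R)^\omega$ with $V(x\otimes1)V^*=1\otimes x$ for all $x\in R$.
\item[(R2)] Every action of $G$ on $R$ embeds unitally and equivariantly into $R_\omega$.
\end{itemize}
An action on $D$ has the \emph{weak Rohlin property} if its extension to $R$ has the Rohlin property.
\end{definition}

\begin{definition}[\cite{Sat}, \cite{MS1}, \cite{Sz3}]
An action of $G$ on $D$ has \emph{property (SI)} if, for all invariant positive contractions $e,f\in D_\omega$ with $\tau(e)=0$ and $\inf_m\tau(f^m)>0$, there is an invariant $s\in D_\omega$ with $s^*s=e$ and $fs=s$.
\end{definition}

Condition (R1) is the tracial form of the equivariant approximately inner half flip of \cite{Sz1}, and (R2) supplies Rohlin towers of every kind. If $G$ is amenable, the weak Rohlin property is equivalent to strong outerness (Lemma \ref{Cocycle}), and property (SI) always holds \cite[Theorem B]{Sz3}.

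\begin{theorem}\label{Thm1}
Let $G$ be a torsion-free group with the Haagerup property. Suppose that $\alpha$ and $\beta$ are actions of $G$ on $D$ with the weak Rohlin property and property (SI). Then $\alpha$ and $\beta$ are cocycle conjugate. More precisely, for every finite $K\subset G$ and $\e>0$ there are $\delta\in\Aut(D)$ and a unitary cocycle $(u_g)$ for $\delta\beta\delta^{-1}$ such that
\[
\alpha_g=\Ad u_g\circ\delta\circ\beta_g\circ\delta^{-1}\quad(g\in G),\qquad \|u_g-1\|<\e\quad(g\in K).
\]
\end{theorem}

\begin{theorem}\label{Thm2}
Suppose that $G$ has a free normal subgroup with amenable quotient. Then $G$ has an action on $D$ with the weak Rohlin property and property (SI). If $G$ is also torsion-free, these actions form exactly one cocycle conjugacy class, and their full and reduced crossed products absorb $D$ tensorially.
\end{theorem}

Theorem \ref{Thm2} covers free groups, fundamental groups of closed orientable surfaces, free-by-cyclic groups, and free products of torsion-free amenable groups. For free groups it yields a statement about tuples of automorphisms in which neither property appears.

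\begin{corollary}\label{Generic}
For $1\le n\le\infty$ there is $(\gamma_i)_i\in\Aut(D)^n$ such that the tuples
\[
(\Ad u_i\circ\delta\circ\gamma_i\circ\delta^{-1})_i,\qquad \delta\in\Aut(D),\quad u_i\in U(D),
\]
form a comeagre subset of $\Aut(D)^n$.
\end{corollary}

In contrast with the amenable case, the tracial hypothesis alone is not enough.

\begin{theorem}\label{Thm3}
For $2\le n<\infty$, the free group $F_n$ has an action on $\Zj$ with the weak Rohlin property whose full crossed product does not absorb $\Zj$. In particular, property (SI) cannot be omitted from Theorem \ref{Thm1}.
\end{theorem}

An automorphism with the weak Rohlin property of \cite{Sat} is strongly outer, because its non-zero powers act non-trivially on $R_\omega$. Thus Theorem \ref{Thm1} contains Sato's theorem and \cite[Corollary C]{Gar}. The new case is that of non-amenable groups, for which we know of no earlier uniqueness theorem on $\Zj$. Uniqueness fails in general in the presence of torsion, already for amenable groups (see the introduction of \cite{Gar}). We have not decided whether the actions in Theorem \ref{Thm1} exist for every group with the Haagerup property, nor whether they are generic for every group in Theorem \ref{Thm2}.

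We work with the trace-kernel ideal, following Schafhauser \cite{Sch}, Carri\'on, Gabe, Schafhauser, Tikuisis and White \cite{CGSTW}, and Gardella \cite{Gar}. The stable uniqueness theorem of Gabe and Szab\'o \cite{GS1} introduces an auxiliary representation, which one usually absorbs by means of amenability. Our main step is to absorb it by means of Definition \ref{DefR} and property (SI). Corollary \ref{Generic} has a measure-theoretic predecessor in the metric genericity of the profinite action of $F_n$ \cite{BHI}.

Section 2 treats the Rohlin property on $R$, and Section 3 converts it into norm approximations. In Section 4 we prove a uniqueness theorem for lifts along $D^\omega\to R^\omega$. In Section 5 we deduce a stability property and Theorem \ref{Thm1}. Section 6 contains the proofs of Theorem \ref{Thm2} and Corollary \ref{Generic}, and Section 7 the proof of Theorem \ref{Thm3}.

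We close with notation and standard facts. A \emph{$G$-algebra} is a $C^*$-algebra with an action of $G$, often written $x\mapsto g(x)$. A \emph{morphism} is a unital equivariant $*$-homomorphism, and a superscript $G$ denotes fixed points. Tensor products carry the diagonal action, and $\odot$ is the algebraic tensor product. Inner products are linear in the second variable. We write $\pi:D^\omega\to R^\omega$ for the canonical surjection and $J$ for its kernel. \emph{Saturation} refers to the $\e$-test \cite[Lemma 3.1]{KR}: countably many conditions on countably many bounded elements of an ultrapower have a common solution if every finite set of them has approximate solutions.

The algebra $D$ is simple, nuclear and $\Zj$-stable, and has approximately inner flip. Its automorphisms are approximately inner, and all its unital embeddings into $D^\omega$ are unitarily equivalent. Absorption of $D$ passes to hereditary subalgebras, quotients and extensions. For these facts see \cite{TW} and \cite{Win}. By \cite{DW}, the first factor embedding $E\to E\otimes D$ is a $KK$-equivalence whenever $E$ is separable and absorbs $D$.

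\section{The Rohlin property on the hyperfinite factor}

\begin{lemma}\label{Tracial}
Suppose that an action of $G$ on $R$ satisfies (R2), and let $\sigma$ be another action on $R$.
\begin{enumerate}
\item[(1)] For every separable $S\subset R^\omega$ there is a morphism $(R,\sigma)\to R_\omega\cap S'$.
\item[(2)] If $\sigma$ satisfies (R1), any two morphisms $(R,\sigma)\to R^\omega$ are conjugate by an invariant unitary.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (1) follows from (R2) by passing to a fast subsequence. For (2), compare both morphisms with a third one which commutes with them. This reduces the claim to commuting morphisms, which combine to a trace-preserving morphism of $R\vt R$. Apply it to the components of $V$ and use saturation.
\end{proof}

\begin{lemma}\label{Cocycle}
The Rohlin property is invariant under cocycle conjugacy. For amenable $G$ it is equivalent to outerness.
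\end{lemma}
\begin{proof}
Let $\theta$ have the Rohlin property and let $c$ be a $\theta$-cocycle. The actions $\theta$ and $\Ad c\circ\theta$ agree on $R_\omega$, so only (R1) is in question. We first find a unitary $w\in R^\omega$ with $\theta_g(w)=wc_g$.

Equip $P=M_2(R)$ with the action $\Ad\diag(1,c_g)\circ\theta_g$. The element $X=V\otimes e_{2,1}\in(R\vt P)^\omega$ satisfies $g(X)=X(c_g\otimes1)$. In $(R\vt P^{\otimes m})^\omega$ let $X_k$ be the copy of $X$ using the $k$th factor $P$. Let $E_\xi$, $\xi\in\{1,2\}^m$, be the diagonal matrix units, which are invariant.

By the symmetric chain decomposition \cite{BTK}, there is an injection $\xi\mapsto\xi'$, defined on all but $\binom{m}{\lfloor m/2\rfloor}$ strings, which changes a single entry $k(\xi)$ from $1$ to $2$. Then $W=\sum_\xi X_{k(\xi)}E_\xi$ is a partial isometry with $g(W)=W(c_g\otimes1)$, and $\tau(W^*W)\to1$ as $m\to\infty$. By (R2), the inclusion $R\subset R^\omega$ extends to a morphism of $R\vt P^{\otimes m}$. Saturation gives $w$.

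Passing to a fast subsequence of $V$, we obtain an invariant unitary $V'$ with $V'(x\otimes1)V'^*=1\otimes x$ for $x\in wRw^*$. Then $(w\otimes w)^*V'(w\otimes w)$ verifies (R1) for $\Ad c\circ\theta$.

Applying (R2) to a faithful action shows that every $g\ne1$ acts non-trivially on $R_\omega$, so the Rohlin property implies outerness. For amenable $G$, Proposition \ref{ModelR} below provides an action with the Rohlin property, and every outer action is cocycle conjugate to it \cite{Ocn}.
\end{proof}

Property (SI) is also invariant under cocycle conjugacy, since it involves only the action on $D_\omega$.

\section{Property (SI) and norm approximations}
We use the fact that $J$ is an equivariant $\sigma$-ideal, for every action of every countable group on $D$ (see \cite[Proposition 2.4]{Gar}). That is:
\begin{itemize}
\item[$(\sigma)$] For every separable invariant $C^*$-subalgebra $C\subset D^\omega$ containing $D$, there is a positive contraction $e\in J^G\cap C'$ with $ed=d$ for all $d\in J\cap C$.
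\end{itemize}
Multiplying a self-adjoint lift by $1-e$ and applying functional calculus, we see that every positive contraction in $R_\omega^G$ lifts to one in $D_\omega^G$.

\begin{lemma}\label{Fill}
Suppose that the action on $D$ has property (SI), and let $S\subset J$ be separable.
\begin{enumerate}
\item[(1)] If $q\in D^\omega$ and $\pi(q)$ is a non-zero projection in $R_\omega^G$, then there is a contraction $s\in D_\omega^G$ with $qs=s$, $Ss=0$, and $s^*sd=d$ for $d\in S$.
\item[(2)] There are $s_1,s_2\in D_\omega^G$ with $s_1^*s_1+s_2^*s_2=1$ and $Ss_1=Ss_2=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
Lift $\pi(q)$ to a positive contraction $q_0\in D_\omega^G$. Choose $e$ as in $(\sigma)$ for an algebra containing $S$, $q$ and $q_0$. Property (SI) gives $s\in D_\omega^G$ with $s^*s=e$ and $q_0(1-e)s=s$. Hence $q_0s=s$ and $es=0$. It follows that $ds=des=0$ for $d\in S\cup\{q-q_0\}$, which proves (1). For (2), take $q=1$, $s_1=(1-e)^{1/2}$ and $s_2=s$.
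\end{proof}

Let $C$ be a separable unital $G$-algebra with a unital covariant representation on a separable Hilbert space $\cH$. On $\cH\odot C$ we have the $C$-valued coefficients
\[
\ip{v\otimes c}{xg(v'\otimes c')}=\ip{v}{xgv'}\,c^*g(c'),\qquad x\in C,\ g\in G.
\]
We say that $\cH$ \emph{approximates} $C$ if there are $\xi_n\in\cH^{\oplus\infty}\odot C$ such that
\[
\ip{\xi_n}{xg\xi_n}\to x\qquad\text{for all }x\in C,\ g\in G.
\]
This is a norm version of weak compactness in the sense of Ozawa and Popa \cite{OP}. It passes to minimal tensor products and to matrix amplifications. We regard $L^2(D)=L^2(D,\tau)$ as a covariant representation in the usual way.

\begin{lemma}\label{Approx}
Suppose that the action on $D$ has the weak Rohlin property and property (SI).
\begin{enumerate}
\item[(1)] $L^2(D)$ approximates $D$.
\item[(2)] For every positive definite function $\phi$ on $G$ with $\phi(1)=1$, there are finite families $(z_{n,k})_k$ in $D$ such that
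\[
\sum_k z_{n,k}^*\,x\,g(z_{n,k})\to\tau(x)\phi(g),\qquad x\in D,\ g\in G.
\]
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Represent $V^*$ by contractions $v_n\in D\odot D\subset L^2(D)\odot D$. The elements
\[
\ip{v_n}{xgv_n}=(\tau\otimes\id)\bigl(v_n^*(x\otimes1)g(v_n)\bigr)
\]
are bounded and converge to $x$ in $2$-norm along $\omega$. The errors therefore define a separable subset of $J$. Choose $s_j=(s_{j,n})_n$ for this subset by Lemma \ref{Fill}(2), and put $\xi_n=(v_ns_{1,n},v_ns_{2,n})$. Then
\[
\ip{\xi_n}{xg\xi_n}=\sum_j s_{j,n}^*\ip{v_n}{xgv_n}g(s_{j,n})\to x
\]
in norm along $\omega$. Pass to a subsequence.

(2) A Bogoliubov action on the CAR algebra gives an action on $R$ and an element $y\in R$ with $\|y\|=\sqrt2$ and $\tau(y^*g(y))=\phi(g)$; here $y$ is a multiple of a creation operator. Equip $R\vt R$ with the given action on the first factor and this action on the second. By Lemma \ref{Tracial}, there are commuting morphisms $\chi_1,\dots,\chi_r:R\vt R\to R^\omega$ and invariant unitaries $V_k$ with $V_k^*xV_k=\chi_k(x\otimes1)$ for $x\in R$.

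The column with entries $z_k=r^{-1/2}V_k\chi_k(1\otimes y)$ has norm at most $\sqrt2$, and
\[
\sum_k z_k^*xg(z_k)=\frac1r\sum_k\chi_k\bigl(x\otimes y^*g(y)\bigr).
\]
By independence, this is within $2\|x\|/\sqrt r$ of $\tau(x)\phi(g)$ in $2$-norm. Let $r\to\infty$ and apply Kaplansky's theorem. We obtain a bounded sequence of finite columns over $D$ for which the required convergence holds in $2$-norm. As in (1), multiply these columns on the right by $s_{1,n}$ and by $s_{2,n}$, and stack the two results.
\end{proof}

\begin{lemma}\label{Fields}
Let $P_0\subset P$ be a unital inclusion of separable $G$-algebras, approximated by $\cH_0$ and $\cH$ respectively. Let $X$ be a compact metric space and $X_0\subset X$ a finite set. Then
\[
C=\{f\in C(X,P)\ ;\ f(X_0)\subset P_0\}
\]
is approximated by a countable direct sum of copies of $\cH$, composed with evaluations at points of $X$, and copies of $\cH_0$, composed with evaluations at points of $X_0$.
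\end{lemma}
\begin{proof}
Fix finite subsets of $C$ and $G$. Choose $h_l\in C(X)_+$ with small supports and $\sum_lh_l^2=1$, and points $t_l$ in these supports. We arrange that $h_l$ vanishes on $X_0$ unless $t_l\in X_0$. Take an approximating vector $\xi_l$ for $P_0$ if $t_l\in X_0$, and for $P$ otherwise. Then $\xi=\bigoplus_l\xi_lh_l$ has its second legs in $C$, and
\[
\ip{\xi}{fg\xi}=\sum_lh_l^2\ip{\xi_l}{f(t_l)g\xi_l}\approx\sum_lh_l^2f(t_l)\approx f.\qedhere
\]
\end{proof}

\section{Uniqueness of lifts}
In this section and the next, $G$ is torsion-free and has the Haagerup property. We let $A=(D,\alpha)$ and $B=(D,\beta)$ be actions with the weak Rohlin property and property (SI), and $J$ denotes the kernel of $\pi:B^\omega\to R^\omega$. We quote two theorems.

\begin{itemize}
\item[(HK)] An equivariant $*$-homomorphism of separable $G$-algebras which is a $KK$-equivalence is a $KK^G$-equivalence. This is due to Higson and Kasparov \cite{HK} and Meyer and Nest \cite[Theorem 8.5]{MN}.
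\item[(GS)] Let $I$ and $E$ be separable $G$-algebras, and let $\lambda_0,\lambda_1$ be equivariant representations of $I$ on $\ell^2(E)$ with compact difference. Suppose that $[\lambda_0,\lambda_1]=0$ in $KK^G(I,E)$. Then there are a countably generated $G$-Hilbert $E$-module $Y'$, a covariant representation $\theta$ of $I$ on $Y'$, and unitaries $U_n\in1+\K(\ell^2(E)\oplus Y')$ such that, for all $g\in G$ and $x\in I$,
\[
\|g(U_n)-U_n\|\to0,\qquad\|U_n(\lambda_0\oplus\theta)(x)-(\lambda_1\oplus\theta)(x)U_n\|\to0.
\]
This is the main theorem of \cite{GS1}. The pair is anchored in the sense required there because its cocycles are trivial.
\end{itemize}

We treat two choices of a space $X$, a $G$-algebra $P$ and a subalgebra $I\subset C(X,P)$ simultaneously:
\begin{itemize}
\item[(a)] $X$ is a point and $I=P=A$;
\item[(b)] $X=[0,1]$, $P=A\otimes B$, and $I=\{f\in C(X,P)\ ;\ f(0),f(1)\in1\otimes B\}$.
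\end{itemize}
In both cases Lemma \ref{Approx} holds for $P$, by taking tensor products. Write $L^2(P)_t$ for $L^2(P)$ composed with evaluation at $t$. By Lemma \ref{Fields}, $I$ is approximated by a countable direct sum of representations $L^2(P)_t$.

Furthermore, $I$ contains a unital copy of $D$ whose inclusion is a $KK$-equivalence. In case (b) this copy is $B$. Indeed, $B\to A\otimes B$ is a $KK$-equivalence, so the five lemma, applied to evaluation at the endpoints, shows that $C([0,1],B)\to I$ is one.

Fix a morphism $\Phi:C(X,P)\to R^\omega$ which maps $C(X)$ injectively into $R_\omega$.

\begin{proposition}\label{Lifts}
Let $C$ be a separable unital $G$-algebra which absorbs $D$ as a $C^*$-algebra and is approximated by some covariant representation. Let $\Psi:C\to B^\omega$ and $\lambda_0,\lambda_1:I\to C$ be morphisms with
\[
\pi\Psi\lambda_0=\pi\Psi\lambda_1=\Phi|_I.
\]
Then $\Psi\lambda_0$ and $\Psi\lambda_1$ are conjugate by an invariant unitary of $B^\omega$.
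\end{proposition}

Put $E=\ker(\pi\Psi)$ and $\varphi_i=\Psi\lambda_i$. The next lemma places the auxiliary module of (GS) inside $B^\omega$, orthogonally to the difference of $\varphi_0$ and $\varphi_1$.

\begin{lemma}\label{Absorb}
Let $Y$ be a countably generated $G$-Hilbert $E$-module with a unital covariant representation of $I$. Then there is a linear map $S:Y\to B^\omega$ such that
\[
(S\eta)^*S\eta'=\Psi(\ip{\eta}{\eta'}),\qquad S(xg\eta)=\varphi_0(x)g(S\eta),\qquad\Psi(E)S\eta=0
\]
for all $\eta,\eta'\in Y$, $x\in I$ and $g\in G$.
\end{lemma}
\begin{proof}
It suffices to show the following. Given finitely many $\eta_i\in Y$, finitely many $x\in I$ and $g\in G$, and a tolerance, there are $T_i\in B^\omega$ with
\begin{equation}\label{coeff}
\Psi(E)T_i=0,\qquad T_i^*\varphi_0(x)g(T_j)\approx\Psi(\ip{\eta_i}{xg\eta_j}).
\end{equation}
Saturation then gives exact equalities for a dense sequence $(\eta_i)$ and all $x$ and $g$. The map $\eta_i\mapsto T_i$ extends continuously to $Y$. Its linearity and covariance follow by expanding the squares of the relevant differences.

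\emph{Step 1: reduction to Hilbert spaces.}
Let $\cH_I$ and $\cH_C$ approximate $I$ and $C$, each taken with infinite multiplicity. The separable Hilbert space $\cK=Y\otimes_C\cH_C$ carries a unitary representation of $G$. For $\xi=\sum_pv_p\otimes x_p\in\cH_I\odot I$ and $\zeta=\sum_qw_q\otimes c_q\in\cH_C\odot C$, define
\[
L\eta=\sum_{p,q}v_p\otimes(x_p\eta\otimes w_q)\otimes c_q\ \in\ (\cH_I\otimes\cK)\odot C.
\]
Here $I$ acts on $\cH_I$ only, and $G$ acts diagonally. A direct computation gives
\[
\ip{L\eta}{xgL\eta'}=\bigl\langle\zeta,\ \ip{\eta}{\ip{\xi}{xg\xi}\,g\eta'}\ g\zeta\bigr\rangle.
\]
Choosing first $\xi$ and then $\zeta$, we make this close to $\ip{\eta}{xg\eta'}$. Write $\eta_i=\eta_i'b_i$ with $b_i\in E$. Then the coefficients of the $\eta_i$ are approximated by those of the vectors $(L\eta_i')b_i\in(\cH_I\otimes\cK)\odot E$.

The space $\cH_I\otimes\cK$ is a direct sum of spaces $L^2(P)_{t_l}\otimes\cK_l$, where $\cK_l$ is a representation of $G$ with a cyclic unit vector $\nu_l$. Put $\Omega_l=1\otimes\nu_l$ and $\phi_l(g)=\ip{\nu_l}{g\nu_l}$. By density and sesquilinearity, it is enough to prove \eqref{coeff} for finitely many vectors
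\[
v\otimes b,\qquad v=yh\Omega_l,\quad y\in P,\ h\in G,\ b\in E,\ 1\le l\le m.
\]

\emph{Step 2: realization in $R^\omega$.}
Fix large finite subsets of $C(X,P)$ and $G$. Lemma \ref{Approx}(2) gives $z_{l,1},\dots,z_{l,r}\in P$ such that
\[
\sum_kz_{l,k}^*f(t_l)g(z_{l,k})\approx\tau(f(t_l))\phi_l(g)=\ip{\Omega_l}{fg\Omega_l}
\]
for $f$ and $g$ in these sets. Let $p_l\in\Phi(C(X))''$ be the spectral projection of a small open neighbourhood of $t_l$. It is a non-zero element of $R_\omega^G$.

By Lemma \ref{Tracial}(1), applied to the trivial action, $R_\omega^G$ contains a unital system of matrix units $e_{(l,k),(l',k')}$ of size $mr$ commuting with the image of $\Phi$. Fix an index $o$ and set
\[
q_l=p_le_{o,o}\ne0,\qquad Z_l=\sum_k\Phi(z_{l,k})\,p_l\,e_{(l,k),o}.
\]
Then $Z_l^*\Phi(f)g(Z_{l'})\approx\ip{\Omega_l}{fg\Omega_{l'}}q_{l'}$ in operator norm. For $v=yh\Omega_l$ put $Z(v)=\Phi(y)h(Z_l)$. If the finite sets are large enough, then
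\[
Z(v)^*\Phi(x)g(Z(v'))\approx\ip{v}{xgv'}q_{l'}
\]
in operator norm for all the given $x$, $g$, $v$ and $v'$, where $v'$ lies in the $l'$th summand.

\emph{Step 3: lifting.}
Choose lifts $z(v)$ and $\tilde q_l$ in $B^\omega$. Then
\[
z(v)^*\varphi_0(x)g(z(v'))-\ip{v}{xgv'}\tilde q_{l'}
\]
is the sum of an element of small norm and an element of $J$. Let $S_0\subset J$ consist of these finitely many elements of $J$, together with $\Psi(E)$ and the sets $\Psi(E)z(v)$. Apply Lemma \ref{Fill}(1) to $S_0$ and $\tilde q_l$, obtaining $s_l$. The elements $z(v)s_l\Psi(b)$ satisfy \eqref{coeff} for the vectors $v\otimes b$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Lifts}]
The ideal $E$ absorbs $D$, and $\lambda_0-\lambda_1$ takes values in $E$. Regarding $E$ as the first summand of $\ell^2(E)$, we obtain a class $\mathbf x=[\lambda_0,\lambda_1]\in KK^G(I,E)$. Its restriction along $j:\C\to I$ vanishes, because $\lambda_0$ and $\lambda_1$ are unital.

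Give $D$ the trivial action, and let $\iota_I$ and $\iota_E$ be the first factor embeddings into $I\otimes D$ and $E\otimes D$. The maps $j\otimes\id_D$ and $\iota_E$ are $KK$-equivalences, hence $KK^G$-equivalences by (HK). From $(\mathbf x\otimes\id_D)\circ(j\otimes\id_D)=0$ we get $\mathbf x\otimes\id_D=0$. Then $\iota_E\circ\mathbf x=(\mathbf x\otimes\id_D)\circ\iota_I=0$, so $\mathbf x=0$.

Apply (GS) and set $Y=\theta(1)Y'$. The unitaries $U_n$ asymptotically commute with the invariant projection $(\lambda_0\oplus\theta)(1)$ onto $E\oplus Y$. After compression and polar decomposition, we may assume that $U_n\in1+\K(E\oplus Y)$.

Let $S$ be given by Lemma \ref{Absorb}, and put $\tilde S(b,\eta)=\Psi(b)+S\eta$. Since $\Psi(E)S(Y)=0$, we have $(\tilde S\xi)^*\tilde S\xi'=\Psi(\ip{\xi}{\xi'})$. Hence there is an equivariant $*$-homomorphism
\[
\Xi:\K(E\oplus Y)\to B^\omega,\qquad\Xi(\xi\ip{\xi'}{\cdot\,})=\tilde S\xi\,(\tilde S\xi')^*,
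\]
and $\Xi(b\oplus0)=\Psi(b)$ for $b\in E$. The difference $\varphi_0(x)-\varphi_1(x)$ lies in $\Psi(E)$ and so annihilates $S(Y)$. Therefore
\[
\varphi_i(x)\Xi(T)=\Xi\bigl((\lambda_i\oplus\theta)(x)T\bigr)\qquad\text{for both }i=0,1.
\]
It follows that the unitaries $u_n=1+\Xi(U_n-1)$ are asymptotically invariant and satisfy
\[
u_n\varphi_0(x)-\varphi_1(x)u_n=\Xi\bigl(U_n(\lambda_0\oplus\theta)(x)-(\lambda_1\oplus\theta)(x)U_n\bigr)\to0.
\]
Saturation completes the proof.
\end{proof}

For another way of removing the stabilizing summand, for absorbing representations, see \cite{Sz4}. We shall apply Proposition \ref{Lifts} to the following morphisms $\Psi$.

\begin{lemma}\label{Cylinder}
Let $P_0\subset Q$ be a unital inclusion of separable $G$-algebras. Let $\rho:P_0\to B^\omega$ and $\Theta:Q\to R^\omega$ be morphisms with $\pi\rho=\Theta|_{P_0}$. Then $\rho$ extends to a morphism
\[
\Psi:\{f\in C([0,1],Q)\ ;\ f(1)\in P_0\}\to B^\omega
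\]
with $\pi\Psi(f)=\Theta(f(0))$.
\end{lemma}
\begin{proof}
Choose $e$ as in $(\sigma)$ for a subalgebra $C_1$ which contains $\rho(P_0)$ and lifts of all elements of $\Theta(Q)$. For $h\in C_0[0,1)$, the element $h(e)$ commutes with $C_1$ and annihilates $C_1\cap J$. Thus $h\otimes y\mapsto h(e)\tilde y$, where $\tilde y\in C_1$ is any lift of $\Theta(y)$, defines an equivariant $*$-homomorphism on $C_0([0,1),Q)$. Together with $\rho$ on the constant functions, it gives $\Psi$.
\end{proof}

\section{Stability for actions}
We first construct morphisms by gluing two cones, a method of Tikuisis, White and Winter \cite{TWW}.

\begin{proposition}\label{Exist}
There is a morphism $A\to B_\omega$.
\end{proposition}
\begin{proof}
We use case (b). By (R2) there is an injective morphism $C[0,1]\otimes A\to R_\omega$. Together with $B\subset R$, it gives a morphism $\Phi$ on $Q=C([0,1],A\otimes B)$.

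Apply Lemma \ref{Cylinder} to $B\subset Q$, the inclusion $B\to B^\omega$, and $\Phi$. We obtain $\Psi:C\to B^\omega$, where $C$ consists of the continuous functions $F:[0,1]^2\to A\otimes B$ for which $F(1,\cdot)$ is a constant in $B$. This algebra has $B$ as a tensor factor. Lemma \ref{Fields} applies to it, with a triangle and one of its vertices.

Let $L_i=\{f\in Q\ ;\ f(i)\in B\}$ for $i=0,1$, so that $L_0\cap L_1=I$ and $L_0+L_1=Q$. Define $\lambda_i:L_i\to C$ by
\[
\lambda_0(f)(s,t)=f((1-s)t),\qquad\lambda_1(f)(s,t)=f(s+(1-s)t).
\]
Then $\pi\Psi\lambda_i=\Phi|_{L_i}$. By Proposition \ref{Lifts}, there is an invariant unitary $u$ such that $\Lambda_0=\Psi\lambda_0$ and $\Lambda_1=\Ad u\circ\Psi\lambda_1$ agree on $I$. They have a common linear extension $\Lambda$ to $Q$, which is equivariant and $*$-preserving.

To see that $\Lambda$ is multiplicative, it suffices to check $\Lambda_0(f_0)\Lambda_1(f_1)=\Lambda(f_0f_1)$ for $f_i\in L_i$. Subtracting constants in $B$, we may assume that $f_i(i)=0$. By density we may assume that $f_0=tf_0'$ and $f_1=(1-t)f_1'$ with $f_i'\in L_i$. The image of $C[0,1]\subset I$ commutes with the images of both $\Lambda_i$. With $h=(t(1-t))^{1/2}$ we have $hf_i'\in I$, and hence
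\[
\Lambda_0(f_0)\Lambda_1(f_1)=\Lambda_0(hf_0')\Lambda_1(hf_1')=\Lambda(f_0f_1).
\]
Finally, $\Lambda$ is the identity on $B$, so it maps $A$ into $B_\omega$.
\end{proof}

\begin{proposition}\label{Unique}
Any two morphisms $\psi_0,\psi_1:A\to B^\omega$ are conjugate by an invariant unitary.
\end{proposition}
\begin{proof}
By Proposition \ref{Exist} and saturation, a third morphism commutes with both. We may therefore assume that $\psi_0$ and $\psi_1$ commute. They define a morphism $\rho:A\otimes A\to B^\omega$.

Embed $A\otimes A$ into $Q=M_2(A\otimes A)$ by
\[
\iota(x\otimes y)=\diag(x\otimes y,\ y\otimes x).
\]
By (R2) there is a morphism $\Theta:Q\to R^\omega$. The action $\alpha\otimes\alpha$ on $R\vt R$ satisfies (R1). By Lemma \ref{Tracial}(2), after a conjugation we may assume that $\Theta\iota=\pi\rho$. Lemma \ref{Cylinder} extends $\rho$ to a morphism $\Psi$ on
\[
C=\{f\in C([0,1],Q)\ ;\ f(1)\in\iota(A\otimes A)\}.
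\]
This algebra absorbs $D$, being an extension of algebras which do, and Lemma \ref{Fields} applies to it.

Let $w\in C$ be a path of scalar unitary matrices with $w(0)=e_{1,2}+e_{2,1}$ and $w(1)=1$. Put $\lambda_0(x)=\iota(x\otimes1)$ and $\lambda_1(x)=w\iota(1\otimes x)w^*$. These agree at $0$, so $\pi\Psi\lambda_0=\pi\Psi\lambda_1$. By case (a) of Proposition \ref{Lifts}, the morphisms $\Psi\lambda_0=\psi_0$ and $\Psi\lambda_1=\Ad\Psi(w)\circ\psi_1$ are conjugate by an invariant unitary. Since $\Psi(w)$ is invariant, the claim follows.
\end{proof}

The actions of $G$ on $D$ form a Polish space under pointwise convergence. For a unitary $w\in D$ we call $\alpha^w=\Ad w\circ\alpha\circ\Ad w^*$ an \emph{inner conjugate} of $\alpha$.

\begin{theorem}\label{Stable}
\begin{enumerate}
\item[(1)] The action $\beta$ is a limit of inner conjugates of $\alpha$.
\item[(2)] For all finite $F\subset D$ and $K\subset G$, and all $\e>0$, there is an open neighbourhood $\cV$ of $\alpha$ with the following property. If $\alpha^w\in\cV$, then $w=vz$ for unitaries $v,z\in D$ with
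\[
\|[v,x]\|<\e\quad(x\in F),\qquad\|\alpha_g(z)-z\|<\e\quad(g\in K).
\]
\end{enumerate}
\end{theorem}
\begin{proof}
(1) Proposition \ref{Exist}, with the roles of $A$ and $B$ exchanged, gives a morphism $B\to A^\omega$. It has the form $x\mapsto w^*xw$ for a unitary $w=(w_n)$. Equivariance says that $\alpha^{w_n}\to\beta$ along $\omega$.

(2) Otherwise there are $w_n$ with $\alpha^{w_n}\to\alpha$, none of which has such a factorization. For $w=(w_n)$, the map $x\mapsto w^*xw$ is a morphism $A\to A^\omega$. By Proposition \ref{Unique} it equals $x\mapsto z^*xz$ for an invariant unitary $z$. Then $wz^*\in A_\omega$, which is a contradiction.
\end{proof}

The rest is the intertwining argument of Evans and Kishimoto \cite{EK}.

\begin{lemma}\label{Limit}
Fix a finite $K\subset G$ and $\e>0$. Suppose that inner conjugates $\alpha_0,\alpha_1,\dots$ of $\alpha$ are selected one after another. After the selection of $\alpha_n$ one can specify an open neighbourhood $\cV_n$ of $\alpha_n$ so that the following holds. If $\alpha_{n+1}\in\cV_n$ for all $n$, then $\alpha_n$ converges to $\sigma\circ(\Ad c\circ\alpha_0)\circ\sigma^{-1}$, where $\sigma\in\Aut(D)$ and $c$ is an $\alpha_0$-cocycle with $\|c_g-1\|<\e$ for $g\in K$.
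\end{lemma}
\begin{proof}
Choose increasing finite sets $F_n\subset D$ with dense union, and increasing finite sets $K_n\supset K$ with union $G$. Put $\sigma_0=\id$. Given $\alpha_n$ and $\sigma_n$, let $\cV_n$ be provided by Theorem \ref{Stable}(2) for $\alpha_n$, $F_n\cup\sigma_n(F_n)$, $K_n$ and $2^{-n-2}\e$. Write $\alpha_{n+1}=\alpha_n^{v_nz_n}$ accordingly, and set $\sigma_{n+1}=\Ad v_n\circ\sigma_n$.

Both $\sigma_n$ and $\sigma_n^{-1}$ are pointwise Cauchy, so $\sigma_n$ converges to an automorphism $\sigma$. Moreover, $\sigma_{n+1}^{-1}\alpha_{n+1}\sigma_{n+1}$ is the perturbation of $\sigma_n^{-1}\alpha_n\sigma_n$ by the cocycle $d_{n,g}=\sigma_n^{-1}(z_n\alpha_{n,g}(z_n)^*)$. This cocycle is within $2^{-n-2}\e$ of $1$ on $K_n$. Take $c_g=\lim_nd_{n,g}\cdots d_{0,g}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm1}]
By Theorem \ref{Stable}(1), the inner conjugates of $\alpha$ and those of $\beta$ have the same closure. Starting with $\alpha_0=\alpha$, select inner conjugates $\beta_0,\alpha_1,\beta_1,\alpha_2,\dots$ alternately. Choose each term so close to the preceding one that it lies in the neighbourhoods specified by Lemma \ref{Limit} for the two preceding terms, and so that consecutive distances tend to $0$. The two sequences have the same limit, so
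\[
\sigma\circ(\Ad c\circ\alpha)\circ\sigma^{-1}=\sigma'\circ(\Ad c'\circ\beta_0)\circ\sigma'^{-1},
\]
where we arrange that $c$ and $c'$ are within $\e/2$ of $1$ on $K$. If $\beta_0=\beta^w$, put $\delta=\sigma^{-1}\sigma'\circ\Ad w$ and $u_g=c_g^*\,\sigma^{-1}\sigma'(c'_g)$.
\end{proof}

\section{Bernoulli models}
Let $N$ be a free normal subgroup of $G$ such that $H=G/N$ is amenable, and fix a basis of $N$. Let $\mathcal L$ be the set of kernels of homomorphisms from $N$ to finite groups which kill all but finitely many basis elements. This set is countable and contains $N$. Define
\[
X=\Bigl(G/G\ \sqcup\bigsqcup_{L\in\mathcal L}G/L\Bigr)\times\N,\qquad\Gamma=D^{\otimes X}\cong D,\qquad M=R^{\otimes X}.
\]
Let $\gamma$ be the action of $G$ which permutes the tensor factors. We use two elementary properties.

\begin{itemize}
\item[(i)] All $N$-orbits in $X$ are finite. If $X_0\subset X$ is finite and $N$-invariant, and $v\in U(D\otimes D)$, then $v^{\otimes X_0}$ is $N$-invariant. Hence the flip on $\Gamma\otimes\Gamma$ is a pointwise limit of inner automorphisms given by finitely supported $N$-invariant unitaries.
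\item[(ii)] We have $X\cong X\times\N$ as $G$-sets. Hence for every separable $S\subset\Gamma^\omega$ there is a morphism $\chi:\Gamma\to\Gamma_\omega\cap S'$. Since $\Gamma$ has a unique trace, $\tau(\chi(x)y)=\tau(x)\tau(y)$ whenever $y$ commutes with $\chi(\Gamma)$. The same holds for $M$.
\end{itemize}

The next proof adapts the finite approximation of free group actions and the co-induction argument of Bowen and Tucker-Drob \cite{BT}.

\begin{proposition}\label{ModelR}
The action $\gamma$ has the weak Rohlin property.
\end{proposition}
\begin{proof}
All approximations here are in $2$-norm, on finite sets. Let $\theta$ be an action of $G$ on $R$.

We first construct approximately $N$-equivariant unital embeddings $\psi:R\to M$. It suffices to treat finitely many basis elements $g_i$. Automorphisms of $R$ are approximately inner. So there are a matrix subalgebra $M_d\subset R$ almost containing the given finite set, and unitaries $u_i\in M_d$ with $\theta_{g_i}\approx\Ad u_i$ on that set. The embedding
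\[
R\to L^\infty(U(d))\vt R,\qquad x\mapsto(v\mapsto v^*xv),
\]
carries $\Ad u_i$ to left translation by $u_i$.

Identify the probability space $U(d)$ with $[0,1]$, and approximate these translations weakly by permutations of the dyadic intervals of a common length. Let the other basis elements act trivially. The resulting action on $L^\infty[0,1]\vt R$ factors through $N/L$ for some $L\in\mathcal L$, and is trivial on $R$. Every action of a finite group on a standard probability space is a factor of its Bernoulli shift with base $[0,1]$. Hence this action embeds into $R^{\otimes N/L}\vt R\subset M$, and we obtain $\psi$.

Now let $W=[0,1]^H$, on which $H$ acts essentially freely. Its orbit equivalence relation is hyperfinite \cite{OW}. Choose a root in each class of a large finite subrelation, record the position of a point relative to its root, and lift this position to $G$. Given a finite $K\subset G$, this produces a measurable map $r:W\to G$ with finite range such that
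\[
r(gy)^{-1}g\,r(y)\in N\qquad(g\in K)
\]
for all $y$ outside a set of arbitrarily small measure. These elements of $N$ range over a finite set. Choosing $\psi$ after $r$, we see that
\[
x\mapsto\bigl(y\mapsto\gamma_{r(y)}\psi\theta_{r(y)}^{-1}(x)\bigr)
\]
is an approximately $G$-equivariant embedding $R\to L^\infty(W)\vt M$. There is a morphism $L^\infty(W)\vt M\to M$, so (ii) and saturation give (R2).

For (R1), let $F\subset\Gamma$ be a finite set of finitely supported elements. By (i), there is a finitely supported $N$-invariant unitary $V$ which approximately implements the flip on $\gamma_h^{-1}(F)\otimes1$ for all $h\in r(W)$. The unitary
\[
y\mapsto(\gamma\otimes\gamma)_{r(y)}(V)
\]
is almost invariant under $K$ and approximately implements the flip on $F\otimes1$. It is realized in $M\vt M$ by placing $L^\infty(W)$ on a copy of $G/N$ in $X$ which meets none of the supports involved.
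\end{proof}

\begin{proposition}\label{ModelSI}
The action $\gamma$ has property (SI).
\end{proposition}
\begin{proof}
Fix orthogonal positive contractions $q_1,q_2\in D$ with $\inf_m\tau(q_j^m)>0$. In the first two steps we treat the restriction to $N$. Let $e,f\in\Gamma_\omega^N$ be positive contractions with $\tau(e)=0$ and $\inf_m\tau(f^m)>0$.

\emph{Step 1: a solution in $(\Gamma^\omega)^N$.}
Fix $\e>0$. Put $a=(e-\e)_+^{1/2}$ and $b=h(f)$, where $0\le h\le1$ is continuous, is supported in $[1-\e,1]$, and has $h(1)=1$. Then $\tau(b^2)>0$. Represent $e$ and $b$ by positive contractions $e_n,b_n\in D^{\otimes X_n}$, with $X_n$ finite and $N$-invariant. The support projection $p_n\in M$ of $a_n=(e_n-\e)_+^{1/2}$ satisfies $\tau(p_n)\le\tau(e_n)/\e\to0$ along $\omega$.

Place $q_1,q_2$ at a $G$-fixed point $x_n\notin X_n$, and put $c_{j,n}=\tau(b_n^2q_j^2)$. There is $c>0$ with $c_{j,n}\ge c$ for $\omega$-almost all $n$. Fix such an $n$, and let $E=D^{\otimes(X_n\cup\{x_n\})}$, with weak closure $M_0$.

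The group $N$ acts on $M_0$ through an outer action of a finite group $Q$, so $M_0^Q$ is an irreducible subfactor. By Popa's free independence theorem \cite[Theorem 0.1]{Pop}, $(M_0^Q)^\omega$ contains a Haar unitary $\bar u$ which is free from $M_0$. In particular $\bar u^*M_0\bar u$ is free from $M_0$.

If a projection $p$ is free from an algebra containing $y$, and $\tau(y)=0$, then $\|pyp\|\le2\tau(p)^{1/2}\|y\|$. To see this, let $\mathcal E$ be the projection in the free product Hilbert space onto the reduced words beginning in the algebra of $y$. Then $y=\mathcal Ey+(1-\mathcal E)y\mathcal E$ and $\mathcal Ep\mathcal E=\tau(p)\mathcal E$, which gives the estimate.

Lift $\bar u$ to a $Q$-invariant contraction $u\in E^\omega$. The estimate shows that
\[
a_nu^*b_n^2q_j^2ua_n=c_{j,n}a_n^2+r_j+d_j,\qquad\|r_j\|\le2\tau(p_n)^{1/2},
\]
with $d_j$ in the trace-kernel ideal of $E^\omega$. The finite group action on $E\cong D$ has property (SI) \cite[Theorem B]{Sz3}. Choose $s_1,s_2\in E_\omega^Q$ for $\{d_1,d_2\}$ by Lemma \ref{Fill}(2). Taking a suitable $Q$-invariant component of $\sum_jc_{j,n}^{-1/2}q_jus_j$, we obtain $w_n\in E^Q$ with
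\[
\|w_n\|\le2c^{-1/2},\qquad\|a_nw_n^*b_n^2w_na_n-a_n^2\|\le4c^{-1}\tau(p_n)^{1/2}+1/n.
\]
Thus $s=b\,(w_n)_n\,a$ is $N$-invariant, $s^*s=(e-\e)_+$, and $\|fs-s\|\le\e$. By saturation there is $s\in(\Gamma^\omega)^N$ with $s^*s=e$ and $fs=s$.

\emph{Step 2: a solution in $\Gamma_\omega^N$.}
By (ii), choose $\chi:\Gamma\to\Gamma_\omega$ commuting with $e$, $f$ and $s$. By (i), there are $N$-invariant unitaries $V\in C^*(\Gamma,\chi(\Gamma))$ with $V\chi(x)V^*\approx x$ on any given finite subset of $\Gamma$. They commute with $e$ and $f$. Hence $VsV^*$ is again a solution, and it almost commutes with that finite subset. Apply saturation.

\emph{Step 3: passage to $G$.}
We average along a tower, as in \cite[Proposition 4.2]{Sat}. Suppose that $e$ and $f$ are $G$-invariant. Let $K\subset G$ be finite, let $T\subset H$ be a F\o lner set for $K$, and put $T'=T\cup KT$.

On a copy of $H$ in $X$, let $q$ be the elementary tensor with $q_1$ at the identity and $q_2$ at the other points of $T'^{-1}T'$. It is $N$-invariant, and its translates under $T'$ are mutually orthogonal. Choose $\chi$ as in (ii), commuting with $f$. Then $\inf_m\tau((f\chi(q))^m)>0$, so Step 2 gives $s_0\in\Gamma_\omega^N$ with $s_0^*s_0=e$ and $fs_0=\chi(q)s_0=s_0$. The element
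\[
s=|T|^{-1/2}\sum_{h\in T}h(s_0)
\]
satisfies $s^*s=e$, $fs=s$, and $\|g(s)-s\|^2\le|gT\triangle T|/|T|$ for $g\in K$. Saturation completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm2}]
Existence follows from Propositions \ref{ModelR} and \ref{ModelSI}. The Haagerup property holds for free groups and passes to extensions with amenable quotient \cite[Section 6.1]{CCJJV}. So uniqueness follows from Theorem \ref{Thm1} and Lemma \ref{Cocycle}. Since $X$ has infinitely many fixed points, $\gamma$ is conjugate to $\gamma\otimes\id_D$. This gives the assertion on crossed products.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Generic}]
Identify $\Aut(D)^n$ with the space of actions of $F_n$, and let $\gamma$ be the model. A cocycle for $F_n$ can be prescribed freely on a basis, and all automorphisms of $D$ are approximately inner. Hence the cocycle perturbations of $\gamma$ are dense. Each has the weak Rohlin property and property (SI). By Theorem \ref{Stable}(1), the inner conjugates of $\gamma$ are therefore dense.

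Consider the Banach-Mazur game in $\Aut(D)^n$. At move $k$, the second player selects an inner conjugate $\alpha_k$ of $\gamma$ in the open set offered. The reply is an open neighbourhood of $\alpha_k$ of diameter less than $2^{-k}$, contained in that set and in the set $\cV_k$ of Lemma \ref{Limit}. Any point in the intersection of all moves is $\lim_k\alpha_k$, so it is cocycle conjugate to $\gamma$. Hence the class of $\gamma$ is comeagre \cite[Theorem 8.33]{Kec}.
\end{proof}

\section{An action without property (SI)}
Let $G=F_n$ with basis $\Sigma$, where $2\le n<\infty$. A unitary representation has \emph{gap $\kappa$} if
\[
\sum_{g\in\Sigma}\|gv-v\|^2\ge\kappa\|v\|^2\qquad\text{for all vectors }v.
\]
This property passes to direct sums. In this section juxtaposition of representations denotes their tensor product.

\begin{lemma}\label{Gap}
There is $\kappa>0$ such that for every non-zero finite-dimensional representation $H$ there is a non-zero finite-dimensional representation $\sigma$ for which $H\sigma$ has gap $\kappa$.
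\end{lemma}
\begin{proof}
The group $G$ surjects onto $SL_3(\Z)$, which has property (T). So there is $\kappa_0>0$ such that every representation of this quotient without invariant vectors has gap $\kappa_0$. Let $\sigma$ be an irreducible representation of a finite quotient of $SL_3(\Z)$ with $\dim\sigma\ge2\dim H$.

Regard a unit vector of $H\sigma$ as a Hilbert-Schmidt operator $T:\bar H\to\sigma$. Then $|T^*|$ is a unit vector of $\sigma\bar\sigma$ of rank at most $\dim H$. Its component along the scalars has squared length at most $1/2$, and therefore
\[
\sum_{g\in\Sigma}\bigl\||(gT)^*|-|T^*|\bigr\|_2^2\ge\kappa_0/2.
\]
The inequality $\||S^*|-|T^*|\|_2^2\le2\|S-T\|_2^2$ of \cite{AY} gives the claim with $\kappa=\kappa_0/4$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm3}]
We carry out an equivariant variant of the construction in \cite{JS}. Choose finite-dimensional representations $\pi_k$ so that, in each dimension, every member of a countable dense set of representations occurs infinitely often. We define representations $P_k,Q_k$ of coprime dimensions, starting from $P_1=Q_1=1$. Put $H_k=P_kQ_k$ and
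\[
A_k=\{f\in C([0,1],B(H_k))\ ;\ f(0)\in B(P_k)\otimes1,\ f(1)\in1\otimes B(Q_k)\},
\]
with $G$ acting by conjugation.

Write $P,Q$ for $P_k,Q_k$. By Lemma \ref{Gap}, choose a representation $X=\pi_k\sigma$ such that $H_kQX$ has gap $\kappa$. Then choose $Y$ such that $H_kP(1\oplus QX)Y$ has gap $\kappa$. Taking multiples, we arrange that $\dim X,\dim Y\ge2^{k+1}$ and that $\dim(1\oplus QX)$ divides $\dim Y$. The representations
\[
P_{k+1}=P(1\oplus QX),\qquad Q_{k+1}=Q(1\oplus PY)
\]
then have coprime dimensions. For $f\in A_k$, consider the operator
\[
\diag\Bigl(f(t),\ f(\tfrac{1+t}2)\otimes1,\ f(\tfrac t2)\otimes1,\ f(\tfrac12)\otimes1\Bigr)
\]
on
\begin{equation}\label{blocks}
H_k\oplus H_kQX\oplus H_kPY\oplus H_kPQXY\ \cong\ H_{k+1}.
\end{equation}

Write $f(0)=f_0\otimes1$ and $f(1)=1\otimes f_1$. At $t=0$, group the first block with the third and the second with the fourth. This gives an equivariant unitary which carries the operator to $(f_0\oplus(f(\frac12)\otimes1_X))\otimes1_{Q_{k+1}}$. At $t=1$, group the first block with the second and the third with the fourth. This gives an equivariant unitary which carries it to $1_{P_{k+1}}\otimes(f_1\oplus(f(\frac12)\otimes1_Y))$.

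The two unitaries are joined by a path of equivariant unitaries, since the unitary group of a finite-dimensional $C^*$-algebra is connected. Conjugation by this path defines an injective morphism $A_k\to A_{k+1}$. Let $A$ be the inductive limit.

\emph{The algebra $A$ is isomorphic to $\Zj$.}
Compositions of $t/2$ and $(1+t)/2$ map $[0,1]$ onto any given dyadic interval. So a non-zero element of $A_k$ vanishes nowhere at some later stage, and $A$ is simple. The last block of \eqref{blocks} has normalized dimension at least $1-2^{-k}$. Hence the restriction to $A_k$ of any tracial state of $A$ has mass at least $1-2^{-k}$ at the point $1/2$, and $A$ has a unique tracial state. Since the $A_k$ are prime dimension drop algebras, $A\cong\Zj$ by \cite[Theorem 6.2]{JS}.

\emph{The action has the weak Rohlin property.}
Let $m_k\in R$ be the spectral projection of the centre of $A_k$ at $1/2$. It is invariant, $\tau(m_k)\to1$, and $m_kA_k\cong B(H_k)$ equivariantly. The flip unitary of $m_kA_k\otimes m_kA_k$ is invariant. These flip unitaries define a unitary of $(R\vt R)^\omega$ as in (R1).

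Inside $m_{k+1}A_{k+1}$, the algebra $B(\pi_k)$ acts on the last block of \eqref{blocks}. This copy is invariant and commutes with $A_k$, and the trace of its unit tends to $1$. Hence there is a morphism $B(\pi_l)\to R_\omega$ for each $l$. As in the proof of Proposition \ref{ModelR}, every action of $G$ on $R$ is approximated by conjugation actions on matrix subalgebras. Composing the expectations onto these subalgebras with the above morphisms and using saturation, we obtain (R2).

\emph{The full crossed product does not absorb $\Zj$.}
Represent $A_k$ on $H_k$ by evaluation at $1/2$. The first block of \eqref{blocks} gives an isometry $H_k\to H_{k+1}$ which intertwines the actions of both $A_k$ and $G$. The limit $H_\infty$ is thus a covariant representation of $A$.

By construction each $H_{k+1}\ominus H_k$ has gap $\kappa$. So $0$ is an isolated point of the spectrum of $\sum_{g\in\Sigma}(1-g)^*(1-g)$ on $H_\infty$, with one-dimensional eigenspace $H_1$. The image of the full crossed product $A\rtimes G$ therefore contains a projection of rank one. Thus $\C$ is a hereditary subalgebra of a quotient of $A\rtimes G$, and $A\rtimes G$ does not absorb $\Zj$.

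By Theorem \ref{Thm2}, this action is not cocycle conjugate to $\gamma$ and does not have property (SI).
\end{proof}

\end{document}
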